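\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\DeclareMathOperator{\agr}{agr}

\title{List decoding and perfect hashing via totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The generalized Singleton bound limits the size of a list-decodable code, and a bound of Blackburn and Wild limits the size of a perfect hash family. For fixed length and large alphabet size $q$, both bounds have the form $O(q^{\lceil\kappa\rceil})$ with an explicit rational number $\kappa$, whereas the general constructions reach only about $q^\kappa$. Which exponent is correct has been known only in special cases.

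We show that the exponent is $\lceil\kappa\rceil$ in both problems, for every choice of the parameters. The same construction determines the exponent for separating hash families of every type, and for parent-identifying codes with any number of parents.

Linear codes are obstructed by a dimension count, which produces whole families of forbidden configurations. As in the work of Blasiak, Cohn, Grochow, Pratt, and Umans on the triple product property in Lie groups, we position the parameters so that a real inequality leaves only the trivial configurations. Different configurations call for incompatible positions. We satisfy all of them at once by using the different real embeddings of one number field.
\end{abstract}

\section{Introduction}

A code $C\subseteq[q]^n$ is $(r,L)$-list-decodable if no Hamming ball of radius $r$ contains more than $L$ codewords. When $L=1$ and $q$ is a large prime power, the largest such codes are understood completely, since Reed--Solomon codes meet the Singleton bound. For general $L$, Shangguan and Tamo \cite{ST} proved that
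\[
|C|\le L\,q^{\lceil\kappa\rceil},\qquad\text{where }\kappa=n-\frac{L+1}{L}\,r .
\]
Brakensiek, Gopi, and Makam \cite{BGM} showed that generic Reed--Solomon codes of dimension $\lfloor\kappa\rfloor$ are $(r,L)$-list-decodable, which settles the exponent when $\kappa$ is an integer. Otherwise a gap remains. Goldberg, Shangguan, and Tamo \cite{GST} showed that linear codes are confined to its lower end for a wide range of parameters (see also \cite{Roth}), and they used sparse hypergraphs to construct nonlinear codes of size about $q^\kappa$.

An older problem has the same shape. A code is $t$-hashing if any $t$ codewords take distinct values in some coordinate, so that the coordinates form a perfect hash family. Here the exponent in question is $\kappa=n/(t-1)$. Blackburn and Wild \cite{BW} proved an upper bound of $O(q^{\lceil\kappa\rceil})$, and showed that for $\kappa\ge1$ the best linear codes have size $q^{\lfloor\kappa\rfloor}$. Random codes give $\Omega(q^\kappa)$. The gap reappears for separating hash families \cite{BESZ} and, as Alon and Stav \cite{AlonStav} showed, for the parent-identifying codes used in traitor tracing.

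Behrend's construction of progression-free sets \cite{Behrend} has closed these gaps in particular cases. Problems involving three codewords are covered by the constructions of Ruzsa and Szemer\'edi \cite{RS} and Alon and Shapira \cite{AlonShapira}. Alon, Fischer, and Szegedy \cite{AFS} treated codes of length $4$ with two parents, and Shangguan and Ge \cite{SG} treated $4$-hashing codes of length $4$. Further special cases appear in \cite{GST,WZG}. The difficulty in going further is that Behrend's method needs a linear equation in which one variable is a convex combination of the others. Already for $t=n=4$, the equations that arise cannot all have this form.

In this paper we remove this difficulty, and show that the upper bounds have the right exponent in all of these problems.

\subsection{Results}

Write $\agr(x,w)$ for the number of coordinates in which the words $x$ and $w$ agree. Our main result (Theorem~\ref{thm:main}) says that for all fixed $n\ge k\ge1$ there are codes $C\subseteq[q]^n$ with
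\[
|C|\ge q^k e^{-O(\sqrt{\log q})}
\]
in which any $m$ distinct codewords $x_1,\dots,x_m$ and any word $w$ satisfy
\[
\agr(x_1,w)+\dots+\agr(x_m,w)\le n+(k-1)(m-1).
\]
One code works for all $m$ simultaneously. The size cannot be raised to a constant times $q^k$ when $2\le k<n$ (Theorem~\ref{thm:loss}).

It follows that the generalized Singleton bound is tight up to a factor of $q^{o(1)}$ for every length, radius, and list size (Corollary~\ref{cor:list}). It also follows that the largest $t$-hashing codes have size $q^{\lceil n/(t-1)\rceil-o(1)}$, and that the same holds for separating hash families of every type with total size $t$ (Corollary~\ref{cor:hash}). Finally, we close the gap between the exponents in the bounds of Alon and Stav (Corollary~\ref{cor:ipp}). To our knowledge, each of these statements was open for general parameters.

A similar use of real positivity appears in the work of Blasiak, Cohn, Grochow, Pratt, and Umans \cite{BCGPU}, who studied the triple product property in connection with matrix multiplication. They showed that over an algebraically closed field, a dimension count forces nontrivial solutions of the forbidden equation \cite[Theorem~4.7]{BCGPU}. Over $\R$ they escaped this count by arranging parameters in monotone order, so that any solution must be an equality case of a sum-of-squares inequality \cite[Theorem~4.10]{BCGPU}. The triple product property for subgroups corresponds to the case $(n,k)=(3,2)$ of our problem (Remark~\ref{rem:tpp}).

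Our construction has two main steps. First, we show that every forbidden configuration admits a real choice of parameters for which such an inequality holds (Lemma~\ref{lem:convex}). Second, we realize all these choices as conjugates of a single matrix over a totally real number field (Lemma~\ref{lem:field}). The number field also supplies the passage from $\R$ to a finite alphabet.

Our other ingredients have the following sources. The sphere argument is Behrend's, in the form for convex equations given by Ruzsa \cite{Ruzsa}. The description of a list of codewords by a dependency among spaces of parity checks comes from the theory of higher-order MDS codes \cite{Roth,BGM}. Totally real fields were also used to bring real positivity into a finite extremal problem by Pohoata \cite{Pohoata}, who works with the trace form. We use the embeddings one at a time.

\subsection{Outline}

Section~\ref{sec:background} gives the definitions and the known upper bounds. Section~\ref{sec:barriers} explains what prevents an exact or linear construction. We build the codes in Section~\ref{sec:construction} and draw the consequences in Section~\ref{sec:consequences}. Section~\ref{sec:open} lists some remaining problems.

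\section{Background}\label{sec:background}

Throughout the paper the length $n$ and all parameters other than $q$ are fixed. Implied constants may depend on them, and $o(\cdot)$ refers to the limit $q\to\infty$. We write $[q]=\{1,\dots,q\}$.

\begin{definition}
Let $C\subseteq[q]^n$.
\begin{enumerate}
\item $C$ is \emph{$(r,L)$-list-decodable} if there is no word $w$ such that $\agr(x,w)\ge n-r$ for $L+1$ distinct codewords $x$.
\item $C$ is \emph{$t$-hashing} if for every set of at most $t$ codewords there is a coordinate in which they are pairwise distinct.
\item $C$ is \emph{separating of type $(t_1,\dots,t_b)$}, where $b\ge2$, if for all disjoint $X_1,\dots,X_b\subseteq C$ with $|X_a|=t_a$ there is a coordinate in which no two of the sets $X_a$ have a value in common.
\item A \emph{parent set} of a word $w$ is a set $X$ of at most $s$ codewords such that $w_i\in\{x_i:x\in X\}$ for all $i$. The code is \emph{$s$-parent-identifying} if, for every word that has a parent set, some codeword lies in all of its parent sets.
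\end{enumerate}
\end{definition}

We will match the following three upper bounds.

\begin{theorem}\label{thm:upper}
Let $C\subseteq[q]^n$.
\begin{enumerate}
\item[\textup{(a)}] \textup{\cite{ST}} If $C$ is $(r,L)$-list-decodable and $k=n-\lfloor(L+1)r/L\rfloor\ge1$, then $|C|\le Lq^k$.
\item[\textup{(b)}] \textup{\cite{BW,BESZ}} If $C$ is $t$-hashing with $t\ge2$, or separating of type $(t_1,\dots,t_b)$ with $t_1+\dots+t_b=t$, then $|C|=O(q^{\lceil n/(t-1)\rceil})$.
\item[\textup{(c)}] \textup{\cite{AlonStav}} If $C$ is $s$-parent-identifying with $s\ge2$, and $u=\lfloor(s+2)^2/4\rfloor$, then $|C|=O(q^{\lceil n/(u-1)\rceil})$.
\end{enumerate}
\end{theorem}

All the corresponding lower bounds will come from a single property.

\begin{definition}
A code $C$ of length $n$ has the \emph{$k$-agreement property} if for every $m\ge1$, all distinct $x_1,\dots,x_m\in C$, and every word $w$,
\begin{equation}\label{eq:agreement}
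\sum_{v=1}^m\agr(x_v,w)\le n+(k-1)(m-1).
\end{equation}
\end{definition}

Taking $m=2$ and $w=x_1$ shows that two distinct codewords agree in at most $k-1$ coordinates. In particular $|C|\le q^k$.

\begin{remark}\label{rem:tpp}
For $n=3$ and $k=2$, the property says that two codewords agree in at most one coordinate and that there is no \emph{triangle}, meaning three codewords whose three pairs agree in three different coordinates. Suppose that subgroups $H_1,H_2,H_3$ of a group $G$ have the triple product property, so that $h_1h_2h_3=1$ with $h_i\in H_i$ only if every $h_i=1$. Then the words $(gH_1,gH_2,gH_3)$ for $g\in G$ form a code of this kind. The code has size $q^{2-o(1)}$ when $|H_i|=|G|^{1/2-o(1)}$ for each $i$, which is the packing bound of \cite{BCGPU}.
\end{remark}

\section{Barriers for linear codes}\label{sec:barriers}

The two observations in this section are not needed for the construction, but they explain its form. The first is a standard application of the Ruzsa--Szemer\'edi theorem, as in \cite{AFS,SG}.

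\begin{theorem}\label{thm:loss}
If $2\le k<n$ and $C\subseteq[q]^n$ has the $k$-agreement property, then $|C|=o(q^k)$.
\end{theorem}

\begin{proof}
At least $|C|/q^{k-2}$ codewords share the same first $k-2$ symbols. Any two of them agree in at most one further coordinate. Their restrictions to coordinates $k-1$, $k$, and $k+1$ are therefore distinct, and they form a linear $3$-uniform hypergraph on $3q$ vertices.

Suppose that three of these restrictions form a triangle. Let $w$ consist of the common prefix, then the three shared symbols, and then the remaining symbols of one of the three codewords. The total agreement with $w$ is at least
\[
3(k-2)+6+(n-k-1)=n+2(k-1)+1,
\]
contrary to \eqref{eq:agreement}. A linear $3$-uniform hypergraph on $3q$ vertices with no triangle has $o(q^2)$ edges \cite{RS}, and the theorem follows.
\end{proof}

In particular, a linear code of dimension $k$ over a large finite field cannot have the $k$-agreement property in this range. The next proposition measures how badly the underlying linear equations fail. It plays the role that the fiber dimension theorem plays in \cite{BCGPU}.

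\begin{proposition}\label{prop:dimension}
Let $C$ be a linear code of length $n$ and dimension $k$ over any field. Let $T_1,\dots,T_m$ be sets with union $[n]$ and total size $n+(k-1)(m-1)+1$. Then the tuples $(x_1,\dots,x_m,w)$ in which each $x_v\in C$ agrees with $w$ on $T_v$ form a vector space of dimension at least $k+m-2$.
\end{proposition}

\begin{proof}
There are $km+n$ unknowns and $n+(k-1)(m-1)+1$ linear equations.
\end{proof}

The trivial solutions $x_1=\dots=x_m=w$ account for only $k$ of these dimensions. Our codes will be subsets of linear codes, cut out by $k$ sphere equations in a space of large dimension. So few equations cannot eliminate the other solutions by a dimension count. They will do so because a sum of real squares vanishes only trivially.

\section{Constructions over totally real fields}\label{sec:construction}

This section is devoted to the proof of our main theorem.

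\begin{theorem}\label{thm:main}
For all integers $n\ge k\ge1$ there is a constant $c$ such that for every $q\ge2$, some code $C\subseteq[q]^n$ with
\[
|C|\ge q^k e^{-c\sqrt{\log q}}
\]
has the $k$-agreement property.
\end{theorem}

For $k=1$ the $q$ constant words suffice, so we assume that $k\ge2$. A message will be a $k\times h$ matrix $P$ over a number field. Up to a scalar factor, we will encode it as $AP$ for a fixed $n\times k$ matrix $A$. The $n$ rows of $AP$ are the symbols of the codeword.

\subsection{A linear relation among nearby codewords}

Let $Y$ be an $n\times(k-1)$ matrix of independent indeterminates, and let $F=\Q(Y)$ be the field they generate. For $T\subseteq[n]$, set
\[
\Phi(T)=\{\psi\in F^n:\ \psi^\top Y=0\text{ and }\psi_i=0\text{ for all }i\notin T\}.
\]
Then $\dim\Phi(T)\ge|T|-(k-1)$. Each of these spaces lies in $\Phi([n])$, which has dimension exactly $n-(k-1)$ because $Y$ has rank $k-1$.

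\begin{definition}
A sequence $(T_1,\dots,T_m)$ of subsets of $[n]$ is \emph{dependent} if there are vectors $\psi_v\in\Phi(T_v)$, not all zero, whose sum is zero. It is a \emph{circuit} if it is dependent and no proper subsequence is dependent.
\end{definition}

\begin{lemma}\label{lem:circuit}
If $|T_1|+\dots+|T_m|>n+(k-1)(m-1)$, then some subsequence of $(T_1,\dots,T_m)$ is a circuit.

If $(T_1,\dots,T_m)$ is a circuit, then $2\le m\le n-k+2$, and there are vectors $\psi_v\in\Phi(T_v)$ with entries in $\Z[Y]$ such that $\psi_1+\dots+\psi_m=0$ and $\psi_2,\dots,\psi_m$ are linearly independent over $F$.
\end{lemma}

\begin{proof}
Under the first hypothesis,
\[
\sum_{v=1}^m\dim\Phi(T_v)\ge\sum_{v=1}^m|T_v|-(k-1)m>n-(k-1)=\dim\Phi([n]).
\]
Hence the sequence is dependent, and a shortest dependent subsequence is a circuit.

Given a circuit, choose vectors $\psi_v$ witnessing that it is dependent, and clear denominators. Clearly $m\ge2$. A nontrivial linear relation among $\psi_2,\dots,\psi_m$ would show that $(T_2,\dots,T_m)$ is dependent, since minimality forces every $\psi_v$ to be nonzero. So these $m-1$ vectors are independent. They lie in $\Phi([n])$, which gives $m-1\le n-k+1$.
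\end{proof}

There are thus only finitely many circuits. For each one we fix vectors $\psi_1,\dots,\psi_m$ as in the lemma. Since their entries are polynomials with integer coefficients, we may evaluate them at any $n\times(k-1)$ matrix $B$ over a field. The resulting vector $\psi_v(B)$ is supported on $T_v$, and
\begin{equation}\label{eq:specialize}
\psi_v(B)^\top B=0,\qquad \sum_{v=1}^m\psi_v(B)=0.
\end{equation}

Now let $A$ be an $n\times k$ matrix and $j\in[k]$. Write $a_j$ for the $j$th column of $A$, and $A^{(j)}$ for the matrix that remains when this column is deleted. For the given circuit, define
\[
\gamma_v(A,j)=\psi_v(A^{(j)})^\top a_j\qquad(1\le v\le m).
\]
Each $\gamma_v(A,j)$ is a polynomial in the entries of $A$ with integer coefficients, and $\sum_v\gamma_v(A,j)=0$ by \eqref{eq:specialize}.

\begin{lemma}\label{lem:relation}
Let $(T_1,\dots,T_m)$ be a circuit. Let $A$, $P_1,\dots,P_m$, and $W$ be matrices over a field, of sizes $n\times k$, $k\times h$, and $n\times h$ respectively. Suppose that for each $v$, the matrices $AP_v$ and $W$ have the same $i$th row whenever $i\in T_v$. If $y_v$ denotes the $j$th row of $P_v$, then
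\[
\sum_{v=1}^m\gamma_v(A,j)\,y_v=0.
\]
\end{lemma}

\begin{proof}
Put $\phi_v=\psi_v(A^{(j)})$. This vector is supported on $T_v$, so $\phi_v^\top W=\phi_v^\top AP_v$. By \eqref{eq:specialize} it is orthogonal to every column of $A$ other than $a_j$, so $\phi_v^\top AP_v=\gamma_v(A,j)\,y_v$. Summing over $v$ gives the result, because $\sum_v\phi_v=0$.
\end{proof}

\subsection{Making the relation convex}

We want the relation of Lemma~\ref{lem:relation} to express $y_1$ as a convex combination of $y_2,\dots,y_m$. The vectors $\psi_v(A^{(j)})$ do not depend on the column $a_j$, and so we are free to use that column to control the signs.

\begin{lemma}\label{lem:convex}
For every circuit $(T_1,\dots,T_m)$ and every $j\in[k]$, the set
\[
U=\{A\in\R^{n\times k}:\ \gamma_v(A,j)>0\text{ for }2\le v\le m\}
\]
is open and nonempty.
\end{lemma}

\begin{proof}
The set is open because the $\gamma_v$ are polynomials. By Lemma~\ref{lem:circuit}, the matrix with columns $\psi_2,\dots,\psi_m$ has a minor of order $m-1$ that is a nonzero polynomial in $Y$. Choose a real matrix $B$ at which this minor does not vanish. Then $\psi_2(B),\dots,\psi_m(B)$ are linearly independent, so there is a vector $z\in\R^n$ with $\psi_v(B)^\top z=1$ for $2\le v\le m$. The matrix with $A^{(j)}=B$ and $a_j=z$ belongs to $U$.
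\end{proof}

The sets $U$ for different circuits need not have a common point. However, a matrix over a number field has many real conjugates, and they can be placed independently of one another.

\begin{lemma}\label{lem:field}
There are a totally real number field $K$ and a matrix $A\in K^{n\times k}$ with the following property. For every circuit $(T_1,\dots,T_m)$ and every $j\in[k]$, some embedding $\sigma\colon K\to\R$ satisfies
\[
\sigma(\gamma_v(A,j))>0\qquad\text{for }2\le v\le m.
\]
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_f$ be the open sets provided by Lemma~\ref{lem:convex}, one for each circuit and each $j$. Choose a totally real field $K$ of degree $d\ge f$, such as $\Q(\cos(2\pi/\ell))$ for a large prime $\ell$, and let $\sigma_1,\dots,\sigma_d$ be its embeddings into $\R$.

The map $(\sigma_1,\dots,\sigma_d)$ sends a $\Q$-basis of $K$ to a basis of $\R^d$, so its image is dense. Applying this to each entry, we find $A\in K^{n\times k}$ with $\sigma_i(A)\in U_i$ for $1\le i\le f$. Finally, $\sigma_i(\gamma_v(A,j))=\gamma_v(\sigma_i(A),j)$ because $\gamma_v$ has integer coefficients.
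\end{proof}

\begin{remark}
When $k=2$ one can see concretely what is happening. Let the $i$th row of $A$ be $(1,\lambda_i)$. A cycle of codewords that agree successively in distinct coordinates $i_1,\dots,i_m$ gives a relation with coefficients $\lambda_{i_{v+1}}-\lambda_{i_v}$, where the subscripts are taken modulo $m$. This relation is convex if $\lambda_{i_1}<\dots<\lambda_{i_m}$. For $n\ge4$, no real numbers $\lambda_i$ make all of these relations convex. If instead the $\lambda_i$ are the roots of a rational polynomial with $n$ real roots and Galois group $S_n$, then each ordering occurs under some embedding of the splitting field.
\end{remark}

\subsection{Spheres in the ring of integers}

For $y,y'\in K^h$, write $\langle y,y'\rangle=\sum_{l=1}^h y_ly'_l\in K$. Our spheres are the level sets of $\langle y,y\rangle$. Since the radius is fixed as an element of $K$, such a set lies on a Euclidean sphere under every embedding.

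\begin{lemma}\label{lem:sphere}
Let $m\ge2$. Suppose that $y_1,\dots,y_m\in K^h$ all have the same value of $\langle y_v,y_v\rangle$, and that $\gamma_1,\dots,\gamma_m\in K$ satisfy
\[
\sum_{v=1}^m\gamma_v=0\qquad\text{and}\qquad\sum_{v=1}^m\gamma_vy_v=0.
\]
If some embedding $\sigma\colon K\to\R$ has $\sigma(\gamma_v)>0$ for $2\le v\le m$, then $y_1=\dots=y_m$.
\end{lemma}

\begin{proof}
Let $\nu$ be the common value of $\langle y_v,y_v\rangle$. Then
\[
\sum_{v=2}^m\gamma_v\langle y_v-y_1,y_v-y_1\rangle
=2\nu\sum_{v=1}^m\gamma_v-2\Big\langle\sum_{v=1}^m\gamma_vy_v,\;y_1\Big\rangle=0.
\]
Applying $\sigma$ turns the left side into a positive combination of squares of real numbers. Hence $\sigma(y_v-y_1)=0$ for every $v$, and $\sigma$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K$ and $A$ from Lemma~\ref{lem:field}. Let $d=[K:\Q]$, let $\beta_1,\dots,\beta_d$ be a $\Z$-basis of the ring of integers of $K$, and choose a positive integer $D$ such that $DA$ has integral entries. For a positive integer $H$, let
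\[
\mathcal B(H)=\{b_1\beta_1+\dots+b_d\beta_d:\ b_i\in\Z\text{ and }|b_i|\le H\},
\]
which has $(2H+1)^d$ elements. There is a positive integer $c_1$, independent of $H$, such that
\[
x^2\in\mathcal B(c_1H^2)\qquad\text{and}\qquad \sum_{j=1}^kDA_{ij}x_j\in\mathcal B(c_1H)
\]
for all $i\in[n]$ and all $x,x_1,\dots,x_k\in\mathcal B(H)$. All these choices depend only on $n$ and $k$.

For $y\in\mathcal B(H)^h$ we have $\langle y,y\rangle\in\mathcal B(c_1hH^2)$. By the pigeonhole principle, $\langle y,y\rangle$ is constant on some set $S\subseteq\mathcal B(H)^h$ with
\begin{equation}\label{eq:size}
|S|\ge\frac{(2H+1)^{dh}}{(2c_1hH^2+1)^d}.
\end{equation}
Our messages are the $|S|^k$ matrices $P$ of size $k\times h$ whose rows all lie in $S$. We encode $P$ as $DAP$, regarded as a word of length $n$ over the alphabet $\Sigma=\mathcal B(c_1H)^h$.

We claim that distinct messages $P_1,\dots,P_m$ and any word $W\in\Sigma^n$ satisfy
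\begin{equation}\label{eq:messages}
\sum_{v=1}^m\agr(DAP_v,W)\le n+(k-1)(m-1).
\end{equation}
Suppose not, and let $T_v$ be the set of rows in which $DAP_v$ and $W$ agree. By Lemma~\ref{lem:circuit}, after passing to a subsequence we may assume that $(T_1,\dots,T_m)$ is a circuit, and in particular that $m\ge2$.

Fix $j\in[k]$, and let $y_v\in S$ be the $j$th row of $P_v$. Lemma~\ref{lem:relation}, applied to $W/D$, gives $\sum_v\gamma_v(A,j)y_v=0$. The coefficients sum to zero, and by Lemma~\ref{lem:field} some embedding makes all but the first of them positive. Lemma~\ref{lem:sphere} now gives $y_1=y_2$. Since $j$ was arbitrary, $P_1=P_2$. This contradiction proves \eqref{eq:messages}.

Two distinct messages cannot have the same encoding, since \eqref{eq:messages} would then give $2n\le n+k-1$. We therefore have a code of size $|S|^k$ over $\Sigma$ with the $k$-agreement property. The property persists over any larger alphabet, because the new symbols agree with no codeword.

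It remains to choose $h$ and $H$. We may assume that $q$ is large, since for bounded $q$ a single codeword suffices once $c$ is large enough. Put
\[
h=\big\lceil\sqrt{\log q}\,\big\rceil\qquad\text{and}\qquad R=q^{1/(dh)},
\]
and let $H$ be the largest integer with $2c_1H+1\le R$. Then $|\Sigma|\le R^{dh}=q$. Since $R\to\infty$, we have $H\ge1$, and maximality gives
\[
R<2c_1(H+1)+1\le2c_1(2H+1).
\]
Also $2c_1hH^2+1\le3c_1hR^2$. Substituting these estimates into \eqref{eq:size}, we obtain
\[
|S|\ge q\,(2c_1)^{-dh}\,(3c_1h)^{-d}\,q^{-2/h}=q\,e^{-O(\sqrt{\log q})}.
\]
The code therefore has at least $q^ke^{-O(\sqrt{\log q})}$ codewords.
\end{proof}

\section{Consequences for list decoding and hashing}\label{sec:consequences}

In each corollary below the upper bound is Theorem~\ref{thm:upper}, so only the lower bound needs proof. Each $o(1)$ in an exponent may be taken to be $O(1/\sqrt{\log q})$.

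\begin{corollary}\label{cor:list}
Let $n,L\ge1$ and $r\ge0$ be integers, and suppose that $k=n-\lfloor(L+1)r/L\rfloor\ge1$. Then the largest $(r,L)$-list-decodable code in $[q]^n$ has size $q^{k-o(1)}$.
\end{corollary}

\begin{proof}
Take a code from Theorem~\ref{thm:main}. If $L+1$ codewords were within distance $r$ of one word, then \eqref{eq:agreement} would give $(L+1)(n-r)\le n+(k-1)L$. This rearranges to
\[
\frac{(L+1)r}{L}\ge n-k+1=\left\lfloor\frac{(L+1)r}{L}\right\rfloor+1,
\]
which is false.
\end{proof}

The proof uses only the average distance of the $L+1$ codewords from the word. The corollary therefore holds for average-radius list decoding as well.

\begin{corollary}\label{cor:hash}
For $n\ge1$ and $t\ge2$, the largest $t$-hashing code in $[q]^n$ has size $q^{\lceil n/(t-1)\rceil-o(1)}$. The same is true of the largest separating code of any type $(t_1,\dots,t_b)$ with $t_1+\dots+t_b=t$.
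\end{corollary}

\begin{proof}
Let $k=\lceil n/(t-1)\rceil$, so that $(k-1)(t-1)<n$, and take a code from Theorem~\ref{thm:main}. Suppose that $m\le t$ distinct codewords have a repeated value in every coordinate, and let $w_i$ be a value repeated in coordinate $i$. Their total agreement with $w$ is at least $2n$, so
\[
2n\le n+(k-1)(m-1)<2n.
\]
This contradiction shows that the code is $t$-hashing. A $t$-hashing code is separating of every type with total size $t$.
\end{proof}

\begin{corollary}\label{cor:ipp}
Let $n\ge1$ and $s\ge2$, and put $u=\lfloor(s+2)^2/4\rfloor$. The largest $s$-parent-identifying code in $[q]^n$ has size $q^{\lceil n/(u-1)\rceil-o(1)}$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:hash}, it is enough to know that a $u$-hashing code is $s$-parent-identifying. This implication is due to Staddon, Stinson, and Wei \cite{SSW}, and we recall the argument.

Suppose that $X_1,\dots,X_m$ are parent sets of $w$ with empty intersection, with $m$ as small as possible. For each $a$, choose a codeword $z_a$ that lies in all the sets except $X_a$. These codewords are distinct, and each of the sets contains $m-1$ of them. The union $X_1\cup\dots\cup X_m$ therefore has size at most
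\[
m+m(s-m+1)=m(s+2-m)\le u.
\]
In some coordinate $i$, all members of the union take different values. The unique member with value $w_i$ in that coordinate lies in every $X_a$, a contradiction.
\end{proof}

\begin{remark}
The case $k=2$ of Theorem~\ref{thm:main} can also be stated for hypergraphs. For every $n\ge3$ there is a linear $n$-partite $n$-uniform hypergraph with parts of size $q$ and $q^{2-o(1)}$ edges that contains no \emph{rainbow} Berge cycle, meaning one whose connecting vertices lie in distinct parts. Indeed, a rainbow cycle of length $m$ would produce a word with total agreement at least $2m+(n-m)>n+(m-1)$. For $n=3$ this is the construction of Ruzsa and Szemer\'edi \cite{RS}, and for $n=4$ it is due to Shangguan and Ge \cite{SG}.
\end{remark}

\section{Open problems}\label{sec:open}

Our results determine exponents, and leave a factor of $e^{O(\sqrt{\log q})}$ undecided. Some loss is necessary for $t$-hashing codes of length $t\ge3$, which have size $o(q^2)$ \cite{SG}. Is the largest $t$-hashing code of size $o(q^{\lceil n/(t-1)\rceil})$ whenever $n\ge t$ and $t-1$ does not divide $n$?

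The constant $c$ in Theorem~\ref{thm:main} is very large, because we spend a separate embedding on each circuit and each column. A single embedding can serve many circuits. How small can the degree of $K$ be, and how fast can $n$ grow with $q$? It would also be useful to know whether $A$ can be taken to be a Vandermonde matrix, so that our codes would be subcodes of interleaved Reed--Solomon codes.

Finally, every configuration treated here has one distinguished symbol in each coordinate. The Brown--Erd\H os--S\'os problem also involves configurations in which several different symbols are repeated in the same coordinate, and there Lemma~\ref{lem:convex} has no evident counterpart. Kong, Shangguan, and Wang \cite{KSW} recently obtained a near-quadratic lower bound for the $(9,6)$-problem by introducing a cubic term. Can nonlinear constructions of that kind be combined with a choice of real embeddings?

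\end{document}
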